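# A Lyapunov centre theorem for the von Kármán plate equations on arbitrary smooth domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** *Time-periodic solutions are constructed for a class of Hamiltonian equations with unbounded nonlinearity, with no separation or Diophantine condition on the linear frequencies. It follows that every simple non-resonant mode of a clamped von Kármán plate of arbitrary smooth shape continues to smooth periodic vibrations, for a set of frequencies of density one. Forced vibrations are obtained with no simplicity or non-resonance condition.*

## 1. Introduction and main results

Consider the undamped von Kármán equations
$$u_{tt}+\Delta^2u-[\Psi,u]+qu=[\Phi,u],\qquad \Delta^2\Phi=-[u,u] \tag{1.1}$$
in a bounded smooth domain $\Omega\subset\mathbb R^2$, with the clamped conditions $u=\partial_\nu u=\Phi=\partial_\nu\Phi=0$ on $\partial\Omega$. Here
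$$[u,v]=u_{x_1x_1}v_{x_2x_2}+u_{x_2x_2}v_{x_1x_1}-2u_{x_1x_2}v_{x_1x_2}.$$
The given functions $\Psi,q\in C^\infty(\bar\Omega)$ describe an in-plane load and an elastic foundation. We assume that the clamped operator $A=\Delta^2-[\Psi,\cdot]+q$ is positive definite. This holds in the classical case $\Psi=q=0$.

Each eigenpair $A\phi=\mu^2\phi$ gives a linear vibration $\phi(x)\cos\mu t$. Nonlinear corrections to such vibrations have been computed formally for a long time; see [C-H], for example. The Cauchy problem and the damped dynamics are well understood [C-L]. However, we know of no proof that the undamped periodic vibrations exist on a general domain.

The difficulty comes from the small divisors $\mu_j^2-\omega^2k^2$, where $\mu_j^2$ are the eigenvalues of $A$. Craig and Wayne [C-W] and Bourgain [Bo] handled such divisors for wave equations on an interval and on tori. Their method was extended to Zoll manifolds [B-B-P] and to homogeneous spaces [B-P]. KAM tori for semilinear beam equations on tori are constructed in [E-G-K], and the recent preprint [D] treats a forced Klein–Gordon equation on the disk. These works use detailed knowledge of the spectrum. Baldi [Ba] allows general domains for the forced Kirchhoff equation, whose nonlinearity multiplies $\Delta u$ by a function of time alone.

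For (1.1) there are two obstacles. First, on a general domain no separation of the eigenvalues is known. Second, the nonlinearity contains two derivatives. At amplitude $\delta^{1/2}$ it can move each $\mu_j$ by order $\delta$, however large $j$ is, while the mean spacing of the $\mu_j$ is of order one. Thus a positive proportion of all harmonics $k$ may be singular.

We prove that the hypothesis of the finite-dimensional Lyapunov theorem is nevertheless enough. Suppose that $\mu^2$ is simple and
$$k\mu\ne\mu_j\qquad\text{for all }j\text{ and all odd }k\ge3. \tag{1.2}$$
Then (1.1) has smooth periodic solutions
$$u=\alpha\,\phi(x)\cos\omega t+O(\alpha^2),\qquad \omega^2=\mu^2+\tfrac34\beta\alpha^2,\qquad\beta>0,$$
for a set of $\omega$ of right density one at $\mu$ (Theorem 3.1). Multiple eigenvalues and internal resonances are allowed when the resonant equation has a non-degenerate solution with finitely many modes. The forced problem is solved on every smooth domain (Theorem 3.2). Degenerate resonances and quasi-periodic solutions are not treated.

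The proof is a Newton scheme with truncation in time only. A polynomial bound for the inverse of the linearized operator is obtained by letting its eigenvalues move with the frequency. This technique is from Yuan [Y, §5]; see also [B-B].

We also need decay in $k$. It comes from *barriers*, which are intervals of harmonics across which the linearized equation almost decouples. Six barriers inside a non-resonant interval make a much stronger barrier. Since so few are needed, an averaging argument carries a positive density of barriers through all scales, and the singular harmonics need not be separated. Decoupling at sparse barriers goes back to Simon and Spencer [S-S], and induction on scales to Fröhlich and Spencer [F-S].

In §2 we state an abstract theorem, and in §3 we apply it to (1.1). Its proof occupies §§4–6, the main step being Proposition 5.1. Two measure estimates are proved in the Appendix.

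## 2. A continuation theorem

*2.1. Notation.* Let $H$ be a real Hilbert space. Let $M$ be self-adjoint on $H$, with an orthonormal basis of eigenvectors $\phi_j$ and eigenvalues $0<\mu_1\le\mu_2\le\cdots$. We identify $h(t)=\sum_k h_ke^{ikt}$ with its sequence of coefficients, which lie in the complexification of $H$. Put $\langle k\rangle=1+|k|$ and
$$\|h\|_J^2=\sum_{k\in J}\|h_k\|^2,\qquad \|h\|=\|h\|_{\mathbb Z},\qquad \|h\|_{>R}=\|h\|_{\{|k|>R\}},\qquad |h|_\sigma=\sum_k\langle k\rangle^\sigma\|Mh_k\|.$$

Let $\mathcal S$ be the closed real span in $L^2(\mathbb T;H)$ of the functions $\phi_j\cos kt$ with $k\ge 1$ odd. Let $\Gamma_N$ be the projection on $|k|\le N$, and $\mathcal S_N=\Gamma_N\mathcal S$. For a map depending on a real parameter, a superscript $\mathcal L$ on a norm denotes the supremum plus the Lipschitz constant.

Constants $C$ may depend on the data in Assumptions A–D below. They do not depend on $\delta$, on the parameter or on the scales.

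*2.2. Statement.* Fix $\mu>0$ and a trigonometric polynomial $f\in\mathcal S$, possibly zero. We study
$$M^{-1}w_{tt}+Mw+g(w)=\delta^{3/2}f(\omega t),\qquad \omega^2=\mu^2+\delta s,\quad s\in[1,2]. \tag{2.1}$$
With $w(t)=\delta^{1/2}v(\omega t)$ this becomes
$$F(s,v):=\delta^{-1}(\mu^2M^{-1}v''+Mv)+sM^{-1}v''+g(v)-f=0. \tag{2.2}$$
Let $\mathcal K\subset\mathcal S$ be the closed span of those $\phi_j\cos kt$ with $\mu_j=k\mu$. Let $\Pi$ be the orthogonal projection on $\mathcal K$.

**Assumption A** *(Weyl bound).* $\#\{j:\mu_j\le E\}\le C_0E$ for all $E>0$.

**Assumption B** *(Nonlinearity).* $g(w)=g(w,w,w)$, where $g:D(M)^3\to H$ is trilinear, $\langle g(a,b,c),e\rangle$ is symmetric in its four arguments, and
$$\|g(a,b,c)\|\le C_0\|Ma\|\,\|Mb\|\,\|c\|.$$
In particular $g(a,b,\cdot)$ extends to a bounded self-adjoint operator.

**Assumption C** *(Resonant equation).* There is a $C^1$ curve $\xi(s)$, $s\in[1,2]$, in the span of finitely many of the basis vectors of $\mathcal K$, such that
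$$sM^{-1}\xi''+\Pi(g(\xi)-f)=0. \tag{2.3}$$

**Assumption D** *(Non-degeneracy).* For each $s$, the only $h\in\mathcal K$ satisfying $sM^{-1}h''+3\Pi g(\xi,\xi,h)=0$, coefficient by coefficient, is $h=0$.

**Theorem 2.1.** *Suppose that Assumptions A–D hold. For small $\delta>0$ there is a compact set $\mathcal O_\delta\subset[1,2]$, with $\operatorname{Meas}\mathcal O_\delta\to1$ as $\delta\to0$, such that for each $s\in\mathcal O_\delta$ equation (2.2) has a solution $v\in\mathcal S\cap C^\infty(\mathbb T;D(M))$ with*
$$|v-\xi(s)|_\sigma\le C_\sigma\delta^{1/2}\qquad\text{for every }\sigma\ge0.$$

## 3. Application to the von Kármán equations

*3.1. Assumptions A and B.* Take $H=L^2(\Omega)$, $D(A)=H^4\cap H^2_0$ and $M=A^{1/2}$. Gårding's inequality and positivity give $A\ge c(-\Delta_D)^2$ in the sense of forms, where $\Delta_D$ is the Dirichlet Laplacian. The min-max principle and Weyl's law for $\Delta_D$ give $\mu_j\ge c'j$. This is Assumption A.

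Monotonicity of the operator square root, and interpolation between $D(A^{1/2})=H_0^2$ and $D(A)$, give
$$\|u\|_{H^1}\le C\|A^{1/4}u\|,\qquad \|u\|_{H^3}\le C\|A^{3/4}u\|. \tag{3.1}$$
For $\psi\in H^2$ and $c,e\in H_0^2$, integration by parts gives
$$\int[c,e]\psi=\int[\psi,c]e=-\int\operatorname{cof}(D^2\psi)\nabla c\cdot\nabla e. \tag{3.2}$$

For $a,b,c\in H^3\cap H^2_0$, let $B(a,b)\in H^2_0$ solve $\Delta^2B(a,b)=[a,b]$, and put
$$T(a,b,c)=\tfrac13\big([B(a,b),c]+[B(b,c),a]+[B(c,a),b]\big).$$
Then (1.1) reads $u_{tt}+Au+T(u,u,u)=0$. By (3.2),
$$\int[B(a,b),c]\,e=\int\Delta B(a,b)\,\Delta B(c,e). \tag{3.3}$$
Hence $\int T(a,b,c)e$ is symmetric in its four arguments.

Elliptic regularity and Sobolev embedding give
$$\|B(a,b)\|_{W^{2,\infty}}\le C\|[a,b]\|_{L^2}\le C\|a\|_{H^3}\|b\|_{H^3}.$$
Taking $\psi=B(a,c)$ in (3.2) gives
$$\|\Delta B(a,c)\|_{L^2}\le C\|\nabla a\|_{L^\infty}\|\nabla c\|_{L^2}\le C\|a\|_{H^3}\|c\|_{H^1}.$$
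We estimate the first term of $T$ by (3.2) and the other two by (3.3). This yields
$$\Big|\int T(a,b,c)e\Big|\le C\|a\|_{H^3}\|b\|_{H^3}\|c\|_{H^1}\|e\|_{H^1}.$$
By (3.1), Assumption B holds for
$$g(a,b,c)=A^{-1/4}T(A^{-1/4}a,A^{-1/4}b,A^{-1/4}c).$$
The substitution $w=A^{1/4}u$ turns (1.1) into (2.1) with $f=0$.

A solution given by Theorem 2.1 has $u\in C^\infty(\mathbb R;H^3\cap H_0^2)$. Then $T(u,u,u)$ is smooth in time with values in $L^2$, so the equation gives $u\in C^\infty(\mathbb R;H^4)$. For $m\ge4$, $T$ maps $(H^m\cap H_0^2)^3$ boundedly into $H^{m-2}$. By induction, $u$ and $\Phi=-B(u,u)$ are smooth on $\mathbb R\times\bar\Omega$. The same holds with a smooth force.

*3.2. Free vibrations.*

**Theorem 3.1.** *Let $\mu^2$ be a simple eigenvalue of $A$ satisfying (1.2), with $L^2$-normalized eigenfunction $\phi$. Then $\beta=\|\Delta B(\phi,\phi)\|_{L^2}^2$ is positive. There is a set $\mathcal C\subset(\mu,\infty)$ with*
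$$\lim_{r\downarrow0}r^{-1}\operatorname{Meas}\big(\mathcal C\cap(\mu,\mu+r)\big)=1$$
*such that, for each $\omega\in\mathcal C$, (1.1) has a solution $u,\Phi\in C^\infty(\mathbb R\times\bar\Omega)$ of minimal period $2\pi/\omega$. For every $m$,*
$$u=\alpha\,\phi\cos\omega t+O(\alpha^2)\ \text{ in }C^m(\mathbb R;H^3),\qquad \alpha^2=\frac{4(\omega^2-\mu^2)}{3\beta}.$$

*Proof.* If $\beta=0$, then $[\phi,\phi]=0$. Formula (3.2) with $\psi=|x|^2/2$ then gives $\nabla\phi=0$, which is impossible.

The space $\mathcal K$ is spanned by $\phi\cos t$. For $\xi=a\phi\cos t$, equation (2.3) is
$$-\frac{s}{\mu}a+\frac{3\beta}{4\mu^2}a^3=0.$$
At the root $a=(4s\mu/3\beta)^{1/2}$ the derivative in $a$ is $2s/\mu\neq0$. So Assumptions C and D hold.

Apply Theorem 2.1 with $\delta=2^{-i}$ for all large $i$. Let $\mathcal C$ consist of the numbers $(\mu^2+\delta s)^{1/2}$ with $s\in\mathcal O_\delta$. The period is minimal because the first harmonic is non-zero. ∎

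**Remarks.** (i) Let $f=0$. If a non-zero trigonometric polynomial $\xi_*\in\mathcal K$ solves (2.3) at $s=1$ and is non-degenerate, then $\sqrt s\,\xi_*$ satisfies Assumptions C and D. This gives periodic solutions at multiple eigenvalues and internal resonances.

(ii) On every $\Omega$, all modes satisfy the hypotheses of Theorem 3.1 for a residual set of those $q$ with $A>0$. Each condition $\mu_j\ne k\mu_i$, $i\ne j$, is open. For $k>1$ it is achieved by adding a small constant to $q$. For $k=1$, some smooth perturbation of $q$ splits any multiple eigenvalue to first order. Otherwise two orthonormal eigenfunctions would satisfy both $\phi_1^2=\phi_2^2$ and $\phi_1\phi_2=0$.

*3.3. Forced vibrations.*

**Theorem 3.2.** *Let $p\in C^\infty(\bar\Omega)$, and add $\varepsilon p(x)\cos\omega t$ to the right side of the first equation in (1.1). Let $I\subset(0,\infty)$ be a compact interval. The set of $\omega\in I$ for which there is a smooth $2\pi/\omega$-periodic solution with $\|u\|_{L^\infty}\le\varepsilon^{1/2}$ has measure tending to $|I|$ as $\varepsilon\downarrow0$.*

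*Proof.* Put $\delta=\varepsilon^{2/3}$ and $f=A^{-1/4}p\cos t$. Let $Z_\delta$ be the set of $\omega^2$ for which no such solution exists. It is measurable, because its complement is the projection of a closed subset of a Polish space.

If $\mu$ is not one of the numbers $\mu_j/k$, then $\mathcal K=0$. Theorem 2.1 then applies with $\xi=0$ and gives $\|u\|_{L^\infty}\le C\delta$. Hence
$$\delta^{-1}\operatorname{Meas}\big(Z_\delta\cap[\lambda+\delta,\lambda+2\delta]\big)\to0$$
for all but countably many $\lambda=\mu^2>0$. Integrate in $\lambda$ over compact intervals, and use Fubini's theorem and dominated convergence. ∎

## 4. The linearized equation

*4.1. The operator.* From now on square brackets around operators denote commutators. Fix
$$b=3200,\qquad S=2b+10.$$
For a matrix $W=(W_{kk'})$ of bounded operators put
$$|||W|||=\sum_l\langle l\rangle^S\sup_k\|W_{k+l,k}\|.$$
This norm is submultiplicative and dominates the operator norm. The part of $W$ with $|k-k'|\ge r$ has operator norm at most $r^{-S}|||W|||$.

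Call $v:[1,2]\to\mathcal S$ *admissible* if its values are trigonometric polynomials of bounded degree and $|v-\xi|_S^{\mathcal L}\le\delta^{1/2}$. The derivative of $F$ at $v(s)$ is
$$K(s)=\delta^{-1}\operatorname{diag}_k d(\omega k)+V(s),\qquad d(E)=M-E^2M^{-1},$$
where $V(s)=(V_{k-k'}(s))$ is multiplication by $3g(v,v,\cdot)$. By Assumption B there is $C_1\ge1$, the same for all admissible $v$, such that
$$|||V|||^{\mathcal L}\le C_1,\qquad \|V(s)-3g(\xi(s),\xi(s),\cdot)\|\le C_1\delta^{1/2}. \tag{4.1}$$
The operator $V(s)$ is self-adjoint, preserves $\mathcal S$, and commutes with $k\mapsto-k$. It is norm differentiable at almost every $s$, because $v$ is a Lipschitz curve in a Hilbert space.

All estimates in §§4–5 are uniform over admissible $v$. We take $\delta$ small, so that $\mu\le\omega\le2\mu$ and $(C_1+1)\delta\le1/2$.

The eigenvalues $d_j(E)=(\mu_j^2-E^2)/\mu_j$ of $d(E)$ satisfy
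$$|d_j(E)|\ge\big|\mu_j-|E|\big|. \tag{4.2}$$
Consider any operator $\delta^{-1}\operatorname{diag}_{k\in J}d(E_k)+W$, with $J$ finite, $W$ self-adjoint and $\|W\|\le C_1$. It has the following two properties.

**(a)** A unit eigenvector $h$ with eigenvalue in $[-1,1]$ satisfies $\|\operatorname{diag}d(E_k)h\|\le(C_1+1)\delta$. By (4.2), its components with $|\mu_j-|E_k||\ge1$ have total norm at most $(C_1+1)\delta$.

**(b)** At most $C_0\sum_{k\in J}(|E_k|+1)$ eigenvalues are $\le1$. This follows from min-max and Assumption A.

*4.2. A bound for the inverse.* Let $K_N(s)$ be $\Gamma_NK(s)$ acting on $\mathcal S_N$.

**Lemma 4.1.** *For small $\delta$ and large $N$, we have $\|K_N(s)^{-1}\|\le N^3$ outside a set of $s$ of measure at most $C/N$.*

*Proof.* We claim that there is $e_0\in(0,1)$ with the following property. If $\delta,N^{-1},|e|\le e_0$, $K_Nh=eh$ and $\|h\|=1$, then
$$\sum_kk^2\langle M^{-1}h_k,h_k\rangle\ge C_1+1. \tag{4.3}$$

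Otherwise take a sequence of counterexamples with $e_0\to0$. We may assume that $s\to s_*$ and $h\rightharpoonup h_*$. Property (a) gives $h_*\in\mathcal K$. On the basis vectors of $\mathcal K$ we have $\delta^{-1}d(\omega k)=-sk^2M^{-1}$. Test $K_Nh=eh$ against these vectors and use (4.1). In the limit, $h_*$ solves the equation in Assumption D, so $h_*=0$.

Fix $k_0\ge1$. The finitely many components of $h$ with $|k|\le k_0$ and $\mu_j\le2\mu k_0+1$ tend to zero. By (a), at least half of $\|h\|^2$ eventually lies where $|k|>k_0$ and $\mu_j\le2\mu|k|+1$. There $k^2/\mu_j\ge k_0/(2\mu+1)$. For large $k_0$ this gives (4.3), a contradiction.

Now $\partial_sK=-\operatorname{diag}(k^2M^{-1})+\partial_sV$. By (4.1) and (4.3), $\langle\partial_sK_Nh,h\rangle\le-1$ for the eigenvectors in the claim. By (b), at most $CN^2$ eigenvalues are $\le e_0$. Apply Lemma A.1 with $\eta=N^{-3}$. ∎

*4.3. Barriers.* Here $s$ is fixed and intervals are intervals of integers. The letter $h$ denotes any finitely supported sequence in the complexification of $D(M)$, with no symmetry imposed. Let $P_c$ be the projection on $k>c$.

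**Definition.** An interval $J=[a,a+\ell]$ is an *$\ell$-barrier* if there is a *cut* $c\in J$ such that, for all $h$,
$$\|[V,P_c]h\|\le\ell^{-b}\|h\|+\ell^5\|Kh\|_J. \tag{4.4}$$
It is *non-resonant* if $K_J=1_JK1_J$ is invertible on $J$ with $\|K_J^{-1}\|\le\ell^2$. An integer $k>0$ is *singular* if $|\omega k-\mu_j|<2C_1\delta$ for some $j$.

Let $J^r$ be the $r$-neighbourhood of $J$, and put $\tau(r)=\sum_{|l|>r}\|V_l\|\le C_1r^{-S}$. Applying (4.4) to $1_{J^r}h$ gives the local form
$$\|[V,P_c]h\|\le\ell^{-b}\|h\|_{J^r}+\ell^5\|Kh\|_J+2\ell^5\tau(r)\|h\|. \tag{4.5}$$
For every $c$ we also have
$$\|[V,P_c]h\|\le C_1\|h\|_{[c-r,c+r]}+\tau(r)\|h\|. \tag{4.6}$$

**Lemma 4.2.** *For large $\ell$, an interval $J=[a,a+\ell]$ of positive integers with no singular point is an $\ell$-barrier.*

*Proof.* By (4.2), the inverse of $\delta^{-1}\operatorname{diag}_{k\in J}d(\omega k)$ has norm at most $1/(2C_1)$. The Neumann series gives $|||K_J^{-1}|||\le1$. We have
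$$1_Jh=K_J^{-1}1_JKh-K_J^{-1}1_JV1_{J^c}h.$$
Let $c$ be an integer nearest the midpoint of $J$. Then
$$\|h\|_{[c-\ell/4,c+\ell/4]}\le\|Kh\|_J+C\ell^{-S}\|h\|.$$
Now (4.6) with $r=\ell/4$ gives (4.4). ∎

**Lemma 4.3.** *Let $\ell$ be large. Suppose that $J'=[a,a+\ell^2]$ is non-resonant and contains six $\ell$-barriers at mutual distances at least $3\ell$. Then $J'$ is an $\ell^2$-barrier.*

*Proof.* Denote the cuts by $c_{-3}<c_{-2}<c_{-1}<c_1<c_2<c_3$. For $i=1,2,3$ put $I_i=(c_{-i},c_i]$ and $x_i=\|h\|_{I_i}$. Put also $x_4=\|h\|$ and $y=\|Kh\|_{J'}$. Then
$$K_{J'}1_{I_i}h=1_{I_i}Kh+1_{J'}[V,P_{c_{-i}}-P_{c_i}]h.$$
Use $\|K_{J'}^{-1}\|\le\ell^4$ and (4.5) with $r=\ell$. This gives
$$x_i\le2\ell^{4-b}x_{i+1}+3\ell^9y+C\ell^{9-S}\|h\|,\qquad i=1,2,3.$$
Therefore
$$x_1\le C(\ell^{12-3b}+\ell^{9-S})\|h\|+C\ell^9y\le C\ell^{-2b-1}\|h\|+C\ell^9y.$$
Choose $c$ with $[c-\ell,c+\ell]\subset I_1$. For large $\ell$, (4.6) gives $\|[V,P_c]h\|\le\ell^{-2b}\|h\|+\ell^{10}y$. ∎

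## 5. Existence of barriers and decay of solutions

**Proposition 5.1.** *Let $\delta$ be small, $v$ admissible and $L$ a large integer. There is an integer $\ell\in[L^{1/800},L^{1/400}]$ such that, outside a set of $s$ of measure at most $CL^{-1/200}$, the interval $[a,a+\ell]$ is an $\ell$-barrier for at least $L/2$ integers $a\in(L,2L]$.*

*Proof.* **Case 1: $L\le\delta^{-100}$.** We have $d\omega/ds\ge\delta/(4\mu)$. So for $k\in(L,3L]$ and fixed $j$, the inequality $|\omega k-\mu_j|<2C_1\delta$ holds on a set of $s$ of measure at most $C/L$.

This set is empty unless $|\mu_j-\mu k|\le C\delta L$. There are at most $CL$ such indices $j$, and at most $C(1+\delta L)$ values of $k$ for each. Hence
$$\int_1^2\#\{\text{singular }k\in(L,3L]\}\,ds\le C(1+\delta L)\le CL^{0.99}.$$
Outside a set of measure $CL^{-1/200}$ there are thus at most $L^{0.995}$ singular points. Take $\ell=\lfloor L^{1/400}\rfloor$. Only $o(L)$ of the intervals $[a,a+\ell]$ contain a singular point, and Lemma 4.2 applies to the others.

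**Case 2: $L>\delta^{-100}$.** Put $\ell_0=\lfloor\delta^{-1/4}\rfloor$ and $\ell_{i+1}=\ell_i^2$. Let $\ell_m$ be the last term not exceeding $L^{1/400}$. Then $\ell_m\ge L^{1/800}$.

We shall use Lemma A.2, in which $\mathcal B^+$ denotes the $L^{-1/3}$-neighbourhood of $\mathcal B$. Each application removes a set of $s$ of measure at most $C\delta^{-1}L^{-2/5}$.

*Step 1: singular points.* Let $\mathcal B$ be the set of points of $[\mu L,6\mu L]$ within $2C_1\delta$ of some $\mu_j$. Since $L^{-1/3}\le\delta$, we have $\operatorname{Meas}\mathcal B^+\le C\delta L$. Outside the exceptional set of Lemma A.2,
$$\#\{\text{singular }k\in(L,3L]\}\le C\delta L+L^{9/10}\le C\delta L. \tag{5.1}$$

*Step 2: resonant intervals.* Fix $\ell=\ell_i$ with $1\le i\le m$. Divide $[1,2]$ into at most $2L^{1/20}$ intervals of length at most $L^{-1/20}$. Let $U$ be one of them. Fix $s_0\in U$ and put $\omega_0=\omega(s_0)$. On sequences indexed by $[0,\ell]$ define
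$$K^0(\theta)=\delta^{-1}\operatorname{diag}_kd(\theta+\omega_0k)+1_{[0,\ell]}V(s_0)1_{[0,\ell]},\qquad \theta\in[\mu L/2,7\mu L].$$

Its derivative in $\theta$ is diagonal, with negative entries $-2(\theta+\omega_0k)/(\delta\mu_j)$. These are at most $-1/\delta$ when $\mu_j\le\theta+\omega_0k+1$. By (a), $\langle\partial_\theta K^0h,h\rangle\le-1$ for unit eigenvectors with eigenvalue in $[-1,1]$. By (b), at most $C\ell L$ eigenvalues are $\le1$. Lemma A.1 gives
$$\operatorname{Meas}\{\theta:\operatorname{dist}(0,\operatorname{spec}K^0(\theta))<2\ell^{-2}\}\le CL/\ell. \tag{5.2}$$

Let $\mathcal B$ consist of all numbers $\omega(s)a$ such that $s\in U$, $a\in(L,2L]$ is an integer, and $[a,a+\ell]$ is resonant at $s$. We claim that $\mathcal B^+$ lies in the set (5.2).

For $E,E'\ge1$ with $|E-E'|\le1$,
$$|d_j(E)-d_j(E')|\le3|E-E'|E/\mu_j\le6|E-E'|\,(1+|d_j(E)|). \tag{5.3}$$
The second inequality is clear if $\mu_j\ge E/2$. Otherwise it follows from $|d_j(E)|\ge3E^2/(4\mu_j)$.

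Let $\theta$ be within $L^{-1/3}$ of $\omega(s)a\in\mathcal B$. There is a unit eigenvector $h$ of $K_{[a,a+\ell]}(s)$ with eigenvalue less than $\ell^{-2}$ in modulus. Translate it to $[0,\ell]$. For $0\le k\le\ell$,
$$|\omega(s)(a+k)-(\theta+\omega_0k)|\le L^{-1/3}+C\delta\ell L^{-1/20}.$$
By (5.3), (a) and (4.1),
$$\|K^0(\theta)h\|\le\ell^{-2}+C\delta^{-1}L^{-1/3}+C\ell L^{-1/20}<2\ell^{-2}.$$
The last inequality uses $\delta^{-1}\le L^{1/100}$ and $\ell\le L^{1/400}$. This proves the claim.

Apply Lemma A.2 to $\mathcal B$, for every $U$ and every $i$. Together with Step 1, the removed set has measure at most
$$CL^{1/20}(\log L)\,\delta^{-1}L^{-2/5}\le CL^{-1/4}.$$
For the remaining $s$, (5.1) holds and
$$\#\{a\in(L,2L]:[a,a+\ell_i]\text{ is resonant}\}\le CL/\ell_i,\qquad1\le i\le m. \tag{5.4}$$

*Step 3: counting barriers.* Fix such an $s$. Let $\mathcal A_i$ be the set of $a\in(L,2L]$ for which $[a,a+\ell_i]$ is an $\ell_i$-barrier. By (5.1) and Lemma 4.2,
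$$\#\mathcal A_0\ge(1-C\delta^{3/4})L.$$

For $i<m$ write $\ell=\ell_i$ and $p=\lfloor\ell/4\rfloor$. Let $Z(a)$ be the number of integers $r\in[0,p)$ with $a+4\ell r\in\mathcal A_i$. Summing over $a\in(L,2L]$, we get
$$p(\#\mathcal A_i-\ell^2)\le\sum_aZ(a)\le5L+p\,\#\{a:Z(a)\ge6\}.$$
If $Z(a)\ge6$ and $[a,a+\ell^2]$ is non-resonant, then $a\in\mathcal A_{i+1}$ by Lemma 4.3. With (5.4) this gives
$$\#\mathcal A_{i+1}\ge\#\mathcal A_i-CL/\ell_i.$$
Since $\sum_i\ell_i^{-1}\le C\delta^{1/4}$, we obtain $\#\mathcal A_m\ge L/2$. ∎

**Proposition 5.2.** *Let $L$ be large and $3L\le N\le13L$. Suppose that $V_l=0$ for $|l|>R$, where $R\ge L^{1/400}$ is an integer. Suppose that at $s$ the conclusion of Proposition 5.1 holds and $\|K_N^{-1}\|\le N^3$. Then every $h\in\mathcal S_N$ in the domain of $K_N$ satisfies*
$$\|h\|_{>3L}\le2^{-L/(6R)}\|h\|+2N^4\|K_Nh\|_{>L}. \tag{5.5}$$

*Proof.* Choose greedily $p\ge L/(6R)$ barriers in $(L,3L]$ at mutual distances greater than $R$. Let their cuts be $c_1<\dots<c_p$. Let $Q_i$ be the projection on $|k|>c_i$, which preserves $\mathcal S_N$. Put $x_0=\|h\|$, $x_i=\|Q_ih\|$ and $y=\|K_Nh\|_{>L}$.

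By evenness, $\|[V,Q_i]h\|\le2\|[V,P_{c_i}]h\|$. Also
$$K_NQ_ih=Q_iK_Nh+\Gamma_N[V,Q_i]h.$$
Use (4.5) with $r=R$, noting that $\tau(R)=0$ and $\ell^{-b}\le L^{-4}$. We obtain
$$x_i\le N^3\big(2\ell^{-b}x_{i-1}+3\ell^5y\big)\le\tfrac12x_{i-1}+N^4y.$$
Iteration gives (5.5). ∎

## 6. Iterative lemma and proof of the theorem

*6.1. Iterative constants.* Put
$$\epsilon_0=\delta^{3/4},\quad\epsilon_{n+1}=\epsilon_n^{3/2},\qquad N_0=\lceil|\log\delta|^5\rceil,\quad L_n=\lceil N_n^{5/4}\rceil,\quad N_{n+1}=13L_n.$$
For small $\delta$ we have $N_n^{5/4}\le N_{n+1}\le N_n^{4/3}$. Since $(3/2)^{3/4}>4/3$, induction gives
$$2^{-L_n/(12N_n)}\le\epsilon_n,\qquad\log N_{n+1}\le|\log\epsilon_n|^{3/4}. \tag{6.1}$$
In particular $N_{n+1}^p\le C_p\epsilon_n^{-1/4}$ for every $p$.

*6.2. The first approximation.* For each $k$, the operator $d(\mu k)$ is invertible on the orthogonal complement of its kernel, and the inverse is bounded into $D(M)$. Put
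$$v_0=\xi-\delta\operatorname{diag}_kd(\mu k)^{-1}(1-\Pi)(g(\xi)-f).$$
Only a fixed finite set of $k$ occurs. By (2.3), on $\mathcal O_0=[1,2]$ we have
$$|v_0-\xi|_\sigma^{\mathcal L}\le C_\sigma\delta,\qquad\|F(s,v_0)\|^{\mathcal L}\le C\delta\le\epsilon_0. \tag{6.2}$$

*6.3. The iteration.*

**Iterative Lemma.** *For small $\delta$ there are compact sets $\mathcal O_0\supset\mathcal O_1\supset\cdots$ and admissible maps $v_n:[1,2]\to\mathcal S_{N_n}$ such that:*

1. *$\|F(s,v_n(s))\|^{\mathcal L}\le\epsilon_n$ on $\mathcal O_n$;*
2. *$|v_{n+1}-v_n|_\sigma^{\mathcal L}\le C_\sigma\epsilon_n^{3/4}$ on $[1,2]$, for every $\sigma\ge0$;*
3. *$\operatorname{Meas}(\mathcal O_n\setminus\mathcal O_{n+1})\le CN_n^{-1/200}$.*

*Proof.* Suppose that $v_n$ and $\mathcal O_n$ have been constructed. Write $L=L_n$, $N=N_{n+1}$, $\epsilon=\epsilon_n$ and $F_n(s)=F(s,v_n(s))$. Let $K$ and $V$ correspond to $v_n$. Then $F_n$ has degree at most $3N_n\le L$, and $V$ has degree at most $R=2N_n$.

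Remove from $\mathcal O_n$ the exceptional set of Lemma 4.1 at scale $N$, and those of Proposition 5.1 at scales $L$ and $4L$. Choose a compact subset $\mathcal O_{n+1}$ of the remainder so that 3 holds. On $\mathcal O_{n+1}$ define
$$h=-K_N^{-1}F_n.$$
By (5.5) and (6.1),
$$\|h\|\le N^3\epsilon,\qquad\|h\|_{>3L}\le N^3\epsilon^2.$$

Let $\Delta$ now denote the difference quotient between two points $s,s'\in\mathcal O_{n+1}$. Then
$$K_N(s)\Delta h=-\Delta F_n-(\Delta K_N)h(s').$$
The operator $\Delta K_N=-\operatorname{diag}(k^2M^{-1})+\Gamma_N\Delta V$ has norm at most $CN^2$. It couples only harmonics at distance at most $R\le L$. Hence
$$\|\Delta h\|\le CN^8\epsilon,\qquad\|K_N(s)\Delta h\|_{>4L}\le CN^5\epsilon^2.$$
Apply (5.5) to $\Delta h$ at scale $4L$. Altogether,
$$\|h\|^{\mathcal L}\le CN^8\epsilon,\qquad\|h\|^{\mathcal L}_{>12L}\le CN^9\epsilon^2. \tag{6.3}$$

The equation for $h$ can be written as
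$$Mh_k=\omega^2k^2M^{-1}h_k-\delta(F_n+Vh)_k,\qquad|k|\le N.$$
So (6.3) gives
$$|h|_\sigma^{\mathcal L}\le C_\sigma N^{\sigma+11}\epsilon\le C_\sigma\epsilon^{3/4}. \tag{6.4}$$

Extend $h$ to $[1,2]$, affinely on the gaps of $\mathcal O_{n+1}$ and by constants beyond its extreme points. This preserves (6.4). Put $v_{n+1}=v_n+h$, so that 2 holds. By (6.2) and 2,
$$|v_{n+1}-\xi|_S^{\mathcal L}\le C\delta^{9/16}\le\delta^{1/2}.$$
Thus $v_{n+1}$ is admissible.

On $\mathcal O_{n+1}$ the new error is
$$F(s,v_{n+1})=(1-\Gamma_N)Vh+3g(v_n,h,h)+g(h).$$
The first term involves only the harmonics of $h$ with $|k|>N-R\ge12L$. By (6.3), (6.4) and Assumption B,
$$\|F(s,v_{n+1})\|^{\mathcal L}\le CN^{22}\epsilon^2\le C\epsilon^{7/4}\le\epsilon_{n+1}.$$
This is 1 for $n+1$. ∎

*6.4. Proof of Theorem 2.1.* Let $\mathcal O_\delta=\bigcap_n\mathcal O_n$. By 3, its complement in $[1,2]$ has measure at most $CN_0^{-1/200}$, which tends to zero with $\delta$.

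By 2 and (6.2), $v_n$ converges in every norm $|\cdot|_\sigma$ to a limit $v\in\mathcal S$ with $|v-\xi|_\sigma\le C_\sigma\delta^{1/2}$. The map $F(s,\cdot)$ is continuous from $|\cdot|_2$ to $\|\cdot\|$. So 1 gives $F(s,v)=0$ for $s\in\mathcal O_\delta$. ∎

## Appendix A. Two technical lemmas

**Lemma A.1.** *Let $T(x)=T_0+W(x)$ be self-adjoint for $x$ in a compact interval. Assume that $T_0$ is bounded below with compact resolvent, and that $W$ is bounded, Lipschitz and almost everywhere norm differentiable. Suppose that each $T(x)$ has at most $m$ eigenvalues $\le e_0$. Suppose also that, for almost every $x$, $\langle W'(x)h,h\rangle\le-1$ for all unit eigenvectors with eigenvalue in $[-e_0,e_0]$. Then, for $0<\eta\le e_0$,*
$$\operatorname{Meas}\{x:\operatorname{dist}(0,\operatorname{spec}T(x))<\eta\}\le2m\eta.$$

*Proof.* The ordered eigenvalues $\lambda_i(x)$ are Lipschitz, and only $i\le m$ matter. Let $W$ and $\lambda_i$ be differentiable at $x$. Choose unit eigenvectors $h_y$ for $\lambda_i(y)$. By compactness of the resolvent, they converge to a unit eigenvector $h$ for $\lambda_i(x)$ along some sequence $y\to x$. The identity
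$$(\lambda_i(y)-\lambda_i(x))\langle h_y,h\rangle=\langle(W(y)-W(x))h_y,h\rangle$$
gives $\lambda_i'(x)=\langle W'(x)h,h\rangle$.

Thus $\max(-\eta,\min(\eta,\lambda_i))$ has derivative at most $-1$ almost everywhere on $\{|\lambda_i|<\eta\}$, and derivative zero almost everywhere else. So this set has measure at most $2\eta$. ∎

**Lemma A.2.** *Let $L$ be a large integer and $\mathcal B\subset[\mu L,6\mu L]$. Let $\mathcal B^+$ be the open $L^{-1/3}$-neighbourhood of $\mathcal B$. For $\omega\in[\mu,2\mu]$ outside a set of measure $CL^{-2/5}$,*
$$\#\{a\in(L,3L]\cap\mathbb Z:\omega a\in\mathcal B\}\le\mu^{-1}\operatorname{Meas}\mathcal B^++L^{9/10}.$$

*Proof.* We use the standard device of writing a sum of dilates as a convolution in the logarithmic variable. Put
$$\varphi(y)=\max\big(0,\,1-L^{1/3}\operatorname{dist}(e^y,\mathcal B)\big).$$
It is supported in an interval of bounded length, with $\|\varphi\|_{L^2}\le C$ and $\|\varphi'\|_{L^2}\le CL^{4/3}$. Define
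$$G(x)=\frac1L\sum_{L<a\le3L}\varphi(x+\log a)-\frac1L\int_L^{3L}\varphi(x+\log a)\,da.$$
The number to be estimated is at most $\mu^{-1}\operatorname{Meas}\mathcal B^++L|G(\log\omega)|$.

We have $\widehat G=\rho\,\widehat\varphi$, where
$$\rho(t)=\frac1L\sum_{L<a\le3L}a^{it}-\frac1L\int_L^{3L}a^{it}\,da.$$
Comparing each term with the integral over a unit interval gives $|\rho(t)|\le C|t|/L$.

Van der Corput's estimate [T, Theorem 5.9] states the following. If $\psi$ is real and $C^2$ on an interval of length $X\ge1$, and $0<\lambda\le|\psi''|\le9\lambda$ there, then the sum of $e^{2\pi i\psi(a)}$ over the integers of that interval is $O(X\lambda^{1/2}+\lambda^{-1/2})$.

Take $\psi(a)=t\log a/(2\pi)$. The integral in $\rho$ is $O(L/|t|)$, so
$$|\rho(t)|\le C\big(|t|^{1/2}/L+|t|^{-1/2}\big),\qquad|t|\ge1.$$
Use the first bound for $|t|\le L^{2/3}$ and the second for larger $|t|$. This gives $|\rho(t)|^2\le C(L^{-2/3}+|t|L^{-2})$. By Plancherel's theorem,
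$$\|G\|_{L^2}^2\le CL^{-2/3}\|\varphi\|_{L^2}^2+CL^{-2}\|\varphi\|_{L^2}\|\varphi'\|_{L^2}\le CL^{-2/3}.$$
By Chebyshev's inequality, $|G|\le L^{-1/10}$ outside a set of measure $CL^{-7/15}$. ∎
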